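\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{float,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[framemethod=tikz]{mdframed}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newmdenv[hidealllines=true,backgroundcolor=gray!20,roundcorner=8pt]{shadebox}

\newcommand{\E}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\hJ}{\widehat{\mathcal J}}
\newcommand{\calL}{\mathcal L}
\newcommand{\tO}{\widetilde O}
\newcommand{\Wb}{\overline W}
\newcommand{\opton}{OPT_{on}}
\newcommand{\ride}{\textsc{RideHail}}
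\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\sdp}{sdp}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}

\title{Online Stochastic Constraint Satisfaction:\\ Optimal Approximation of Games Against Nature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How well can an efficient algorithm approximate the optimal online policy of a Bayesian decision problem? For online matching, a close approximation is PSPACE-hard. This hardness is inherited from \emph{games against nature}, in which the variables of a constraint satisfaction problem (CSP) are set one at a time while chance reveals information about the instance.

\smallskip
We determine the approximability of these games in quasi-polynomial time, for every CSP. For any number of rounds and arbitrarily correlated randomness, given by a simulator, our algorithm approximates the optimal online policy to within $\varepsilon$ of the integrality ratio of the \emph{offline} basic semidefinite program. Under the Unique Games Conjecture no better ratio is possible, even without randomness. Raghavendra's theorem thus extends, with the same constants, from NP optimization problems to their PSPACE-hard sequential versions. In particular, the threshold for MAX-SSAT is $7/8$. The main tool is an online algorithm that makes a growing matrix positive semidefinite at polylogarithmic overhead.

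\smallskip
We also give an explicit hardness bound for online stochastic max-weight bipartite matching: under the same conjecture, a $0.877$-approximation of the optimal online policy is NP-hard.
\end{abstract}

\section{Introduction}

Since the 1950s, dynamic programming has told us how to act optimally when chance moves between any two of our moves. Complexity theory later explained why this advice is hard to follow. Such \emph{games against nature} capture PSPACE \cite{Pap85}, and still do so when a small constant error is tolerated \cite{CFLS97}. More recently, these games reappeared in the study of online markets.

Papadimitriou, Pollner, Saberi and Wajc \cite{PPSW21} asked how well efficient algorithms can approximate the optimal \emph{online} policy, whose value we denote by $\opton$. In their \ride{} problem, balls arrive in a known order, independently and with known probabilities. An arriving ball may be matched at once to a free bin, earning the weight of the edge between them. They gave a $0.51$-approximation, since improved to $0.678$ \cite{BDPSW25}. They also proved that approximation within some unspecified constant is PSPACE-hard. The reduction is from MAX-SSAT, the game in which a player and a fair coin take turns setting the variables of a 3CNF formula.

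Two obstacles separate an efficient algorithm from $\opton$. The first is combinatorial, and is present even when nothing is learned over time. The second is the exponentially large tree of possible futures, which raises the complexity from NP to PSPACE. Which of them determines the approximation ratio?

We begin by showing that the first obstacle alone gives an explicit bound for matching. We write UGC for Khot's Unique Games Conjecture \cite{Khot02}.\footnote{A proof of the conjecture was announced in \cite{OAI26}. We keep it as an explicit hypothesis. Our algorithm does not use it.}

\begin{shadebox}
\begin{theorem}\label{thm:hard}
Assuming UGC, it is NP-hard to approximate $\opton$ for \ride{} within a factor of $0.877$.
\end{theorem}
\end{shadebox}

Our main result is that for constraint satisfaction, \emph{the second obstacle costs nothing in the ratio}. Fix a finite set $\Lambda$ of nonnegative payoff functions, each on $k$ variables over an alphabet of size $q$. In a \emph{$\Lambda$-game}, nature draws a weighted instance of the corresponding CSP together with $n$ signals, from an arbitrary joint distribution. The player must set variable $x_t$ after seeing only the first $t$ signals, and earns the value of the final assignment. The distribution is given by a simulator that samples the future given the past, and the weights are polynomially bounded (see Definition~\ref{def:game}).

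This model contains MAX-SSAT. It contains the problem of cutting a random graph whose vertices arrive online. It also contains the online allocation of items, each to one of $q$ candidate buyers, when the valuations are random sums of nonnegative terms involving at most $k$ items each.

Let $\alpha_\Lambda$ be the integrality ratio of the basic semidefinite program (SDP) for the offline CSP. Raghavendra \cite{Rag08} proved that under UGC this is the best ratio for the offline problem.

\begin{shadebox}
\begin{theorem}\label{thm:main}
For every $\Lambda$ and $\varepsilon>0$, there is a randomized online algorithm that earns at least $(\alpha_\Lambda-\varepsilon)\cdot\opton$ in expectation on every $\Lambda$-game of size $N$, and runs in time $2^{(\log N)^{O(1)}}$.

Assuming UGC, no such algorithm achieves $\alpha_\Lambda+\varepsilon$, unless every problem in NP has a randomized quasi-polynomial-time algorithm.
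\end{theorem}
\end{shadebox}

The second statement is Raghavendra's theorem applied to games without randomness; our contribution is the first. It gives ratio $0.878$ for online stochastic MAX-CUT \cite{GW95} and $0.940$ for online stochastic MAX-2SAT \cite{LLZ02,BHZ24}. For MAX-SSAT, no conjecture about unique games is needed.

\begin{corollary}\label{cor:ssat}
For every $\varepsilon>0$, MAX-SSAT has a randomized $(7/8-\varepsilon)$-approximate online algorithm running in quasi-polynomial time, while a $(7/8+\varepsilon)$-approximation is NP-hard.
\end{corollary}

Such guarantees are impossible against a prophet who knows the future. If the graph to be cut is one uniformly random edge, revealed at the end, the prophet always cuts it, while any online policy does so with probability at most $1/2+o(1)$.

Our results have two limitations. The running time in Theorem~\ref{thm:main} is quasi-polynomial, and we do not know whether it can be made polynomial. Also, the theorem does not determine the threshold for \ride{} itself, where feasibility is a hard constraint.

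\subsection{Techniques}

\subsubsection{Hardness}
We use the rare, heavy ``clause balls'' of \cite{PPSW21} to encode an offline CSP that rewards both using bins early and leaving a free bin in each clause. We then choose clauses on which the SDP can hide behind a pairwise independent distribution, as in the work of Austrin and Mossel \cite{AM09}.

\subsubsection{Algorithm}
An SDP solution can be rounded one variable at a time \cite{RS09}. It therefore suffices to produce good SDP vectors online. In round $t$ we must commit to row $t$ of their Gram matrix, and the rows must fit into one positive semidefinite (PSD) matrix whatever nature does next.

The natural attempt is to solve the SDP in hindsight on simulated futures and commit to the conditional expectation of row $t$. This fails. Suppose a random sign $b$ is revealed in round $3$, and the hindsight solution consists of unit vectors with $v_1=v_3=bv_2$. In round $2$ we commit to $\ip{v_1}{v_2}=0$. In round $3$ we then need a unit vector parallel to both.

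\paragraph{\underline{Planning with a Penalty.}}
We let the hindsight solution $X$ see the future, but charge it for the distance between $X$ and its row-by-row forecast $\J X$. The distance is measured in a weighted \emph{trace norm}. In this norm, matrix multiplicative weights converges in polylogarithmically many iterations. Each iteration adds one level of nested simulation, so the depth of the recursion is polylogarithmic rather than $n$.

\paragraph{\underline{Repairing a Matrix Online.}}
The forecast is now close to a PSD matrix, but we learn which one only at the end. We maintain a correction $M$ that only grows in the PSD order and keeps the revealed part of $\J X+M$ positive semidefinite. Since $M$ only grows, we can realize it by adding independent Gaussian noise to a private copy of our past vectors. This copy stays close to the vectors we committed to. The basic step of the repair, given a violated direction $u$, is
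\[
Q\leftarrow Q+Q^{1/2}uu^\top Q^{1/2}.
\]

\paragraph{\underline{Analysis.}}
If $A$ is the correction we would have chosen in hindsight, each step raises $\tr(A\log Q)$ by at least an $\Omega(1/\log N)$ fraction of its cost. This bounds the cost of the repair. By duality, the same bound controls the gradients that arise in planning. Finally, since the instance is random, we do not know in advance which variables matter. We handle this with weights that grow over time.

\subsection{Related Work}

Approximations of the optimal online policy are now called \emph{philosopher inequalities}. They are known for laminar matroids \cite{ANSS19}, bipartite matching \cite{PPSW21,SW21,BDM22,NSW25,BDPSW25}, submodular buyers \cite{STW26}, and optimal stopping with correlations \cite{AAIKS26}. For matching, hardness within some constant has been extended to unweighted graphs \cite{BDPSW25} and to i.i.d.\ arrivals \cite{TY26}. The approximability of stochastic CSPs was studied by Condon et al.\ \cite{CFLS97} and by Hunt, Marathe and Stearns \cite{HMS01}. We know of no earlier algorithm that attains the SDP ratio for all CSPs when the number of rounds is unbounded.

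Swamy and Shmoys \cite{SS12} solve a class of multistage stochastic linear programs with a constant number of stages. The work closest to ours is that of Cetin, Chen and Goldberg \cite{CCG25} and of Zhang and Jaillet \cite{ZJ25}. They evaluate first-order methods recursively along the realized history, and we take from them the idea that the recursion depth is the number of iterations. The former treats packing programs with sparse columns. The latter treats general convex programs, with bounds that depend on the norms of the problem data. The difficulty here is a single dense semidefinite constraint that links all rounds. Penalizing the use of future information goes back to progressive hedging \cite{RW91} and information relaxations \cite{BSS10}. Our regret calculation is the standard one for matrix multiplicative weights \cite{AK07}.

Lemmas~\ref{lem:cover} and~\ref{lem:stein} are weighted, finite-dimensional relatives of the noncommutative Doob and Stein inequalities \cite{Cuc71,PX97,Jun02}. We need the dominating matrix to be built online and monotonically, so we prove both from scratch. Growing PSD matrices also appear, in different problems, in \cite{EKN16,NT26}. Our final rounding step is due to Raghavendra and Steurer \cite{RS09}.

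\section{Preliminaries}\label{sec:prelims}

\paragraph{\underline{Games Against Nature.}}
Fix a finite set $\Lambda$ of rational-valued functions $P:[q]^k\to[0,1]$. A \emph{$\Lambda$-instance} $\phi$ on $n$ variables is a list of constraints $(w_j,P_j,e_j)$ with $w_j>0$, $P_j\in\Lambda$ and $e_j\in[n]^k$. A variable may repeat within $e_j$. We write
\[
\phi(x)=\sum_j w_jP_j(x_{e_j}),\qquad \opt(\phi)=\max_{x\in[q]^n}\phi(x),\qquad W(\phi)=\sum_j w_j .
\]
We discard constraints that pay zero under every assignment. A uniformly random assignment then earns at least $c_\Lambda W(\phi)$, for a constant $c_\Lambda>0$.

\begin{definition}\label{def:game}
A \emph{$\Lambda$-game} is a distribution over \emph{scenarios} $\omega=(\omega_1,\dots,\omega_n,\phi)$, where $\phi$ is a $\Lambda$-instance on $n$ variables. A policy chooses $x_t\in[q]$ as a function of $\omega_1,\dots,\omega_t$, and $\opton$ is the maximum of $\E[\phi(x)]$ over policies. The game is given by a simulator that, on input $(\omega_1,\dots,\omega_t)$, samples $\omega$ conditioned on this prefix. It has \emph{size} $N$ if $n\le N$, a simulator call takes time at most $N$, $W(\phi)\le1$ always, and $\Wb:=\E[W(\phi)]\ge 1/N$.
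\end{definition}

The condition on $\Wb$ excludes games whose value comes from events too rare to be sampled. Note that $\opton\ge c_\Lambda\Wb$. Let $\F_t$ be the $\sigma$-field generated by $\omega_1,\dots,\omega_t$. We may assume that $N$ is large. The notation $\tO(\cdot)$ hides a factor $C(\log N)^C$, where $C$ depends only on $\Lambda$.

\paragraph{\underline{The Basic SDP.}}
Let $d=nq$. Our $d\times d$ matrices are indexed by \emph{coordinates} $i=(t,a)\in[n]\times[q]$, and so consist of $q\times q$ blocks $X_{st}$. We write $X_{\le t}$ for the principal submatrix on the first $t$ blocks.

A solution $(X,\mu)$ of the basic SDP for $\phi$ has two parts. The first is a matrix $X\succeq0$ whose diagonal blocks are diagonal and have trace $1$. The second is, for each $j$, a distribution $\mu_j$ over assignments to the variables of $e_j$, such that
\[
X_{(s,a),(t,b)}=\Pr_{\mu_j}[x_s=a,\ x_t=b]\qquad\text{for all } s,t\in e_j \text{ and } a,b\in[q].
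\]
All entries of $X$ lie in $[-1,1]$. The value of the solution is $\phi(\mu):=\sum_j w_j\E_{\mu_j}[P_j]$, and $\sdp(\phi)$ is the maximum value. We set $\alpha_\Lambda=\inf_\phi\opt(\phi)/\sdp(\phi)$, over nonempty instances.

\begin{proposition}[Raghavendra \cite{Rag08}]\label{prop:rag}
Assume UGC. Let $\phi_0$ be a $\Lambda$-instance with $W(\phi_0)=1$, and let $0<\eta<(\sdp(\phi_0)-\opt(\phi_0))/2$. Given a $\Lambda$-instance $\phi$ with $W(\phi)\le1$, it is NP-hard to distinguish $\opt(\phi)\ge\sdp(\phi_0)-\eta$ from $\opt(\phi)\le\opt(\phi_0)+\eta$.
\end{proposition}

We need a rounding rule that is fixed before the instance is known. Let $c_1,\dots,c_k\in(\RR^D)^q$, so that each $c_r$ consists of one vector $c_{r,a}$ per label $a$. Call this tuple \emph{$\eta$-consistent} with a distribution $\mu$ on $[q]^k$ if
\[
\Big|\ip{c_{r,a}}{c_{r',b}}-\Pr_{y\sim\mu}[y_r=a,\ y_{r'}=b]\Big|\le\eta\qquad\text{for all } r,r',a,b.
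\]
The next lemma is a minimax form of the rounding of \cite{RS09}. We prove it in Appendix~\ref{app}.

\begin{lemma}\label{lem:round}
For every finite $V\subset(\RR^D)^q$ and $\eta>0$, there is a distribution over maps $f:V\to[q]$ such that
\[
\E_f\big[P(f(c_1),\dots,f(c_k))\big]\ge\alpha_\Lambda\E_\mu[P]-O(\eta)
\]
whenever $P\in\Lambda$ and $(c_1,\dots,c_k)\in V^k$ is $\eta$-consistent with $\mu$. The hidden constant depends only on $k$ and $q$.
\end{lemma}

\paragraph{\underline{Matrices.}}
We write $\ip{A}{B}=\tr(A^\top B)$, and use $\|\cdot\|_1$ for the trace norm, $\|\cdot\|_{op}$ for the operator norm, and $|\cdot|$ for the Euclidean norm of a vector. Matrix logarithms are natural. We use the quantum Pinsker inequality (see \cite{Wat18}) in the following form.

\begin{proposition}\label{prop:pinsker}
On PSD matrices of trace $1$, the entropy $-\tr(\sigma\log\sigma)$ is $1$-strongly concave with respect to $\|\cdot\|_1$.
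\end{proposition}

As is customary for SDP algorithms, we treat convex optimization, matrix functions and Gaussian sampling as exact polynomial-time operations.

\paragraph{\underline{Estimation by Simulation.}}
Let $\theta$ be the largest power of two that is at most $N^{-10}$. Suppose a randomized procedure maps a scenario to a number $Z\in[-1,1]$. In round $t$ we can \emph{estimate} $\E[Z\mid\F_t]$ by averaging $N^{O(1)}$ independent runs of the procedure on simulated scenarios. By Hoeffding's inequality, the error exceeds $\theta^2$ with probability at most $2^{-N}$.

We analyze an idealized algorithm in which, at every level of recursion, an estimate with error above $\theta^2$ is replaced by the exact conditional expectation of the idealized procedure being averaged. Run on the same coins, the real and idealized algorithms agree unless some replacement occurs. We make only $2^{(\log N)^{O(1)}}$ estimates, so their expected payoffs differ by $2^{-\Omega(N)}$. From now on, \emph{all estimates have error at most $\theta^2$}.

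\section{Hardness of Approximation}\label{sec:hard}

An offline instance is a game with a single scenario. So the second part of Theorem~\ref{thm:main} follows from Proposition~\ref{prop:rag}, applied to an instance with $\opt(\phi_0)/\sdp(\phi_0)<\alpha_\Lambda+\varepsilon$. The rest of this section proves Theorem~\ref{thm:hard}.

\subsection{An Integrality Gap}
Consider the following payoff on $\{0,1\}^5$. We suppress the factor $1/2$ that scales it into $[0,1]$.
\[
P(y)=(y_1\vee\dots\vee y_5)+\frac3{16}\sum_{r=1}^5(1-y_r).
\]

\begin{lemma}\label{lem:gap}
Some $\{P\}$-instance $\phi_0$ has $\opt(\phi_0)<0.877\cdot\sdp(\phi_0)$.
\end{lemma}
\begin{proof}
Put equal weights, summing to $1$, on all $5$-tuples of distinct variables from $[n]$. Let $\mu$ give probability $3/16$ to each of the five strings with a single $1$, and probability $1/16$ to the all-ones string. Under $\mu$ the bits are pairwise independent with mean $1/4$. So we may use $\mu$ on every constraint, together with the moment matrix of $n$ independent bits of mean $1/4$. This gives $\sdp(\phi_0)\ge1+\frac3{16}\cdot\frac{15}4=\frac{109}{64}$.

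An assignment with a $p$ fraction of zeros has value $1-p^5+\frac{15}{16}p+O(1/n)$. The main term is largest when $p^4=3/16$, where it equals $1+\frac34(3/16)^{1/4}<1.4936$. Since $0.877\cdot\frac{109}{64}>1.4936$, any large enough $n$ will do.
\end{proof}

\subsection{The Reduction to \ride}
\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $\phi$ be a $\{P\}$-instance with $n$ variables and $m$ constraints, and let $\eta>0$. Create one bin per variable. For $t\le n$, ball $t$ arrives with probability $1$ and is adjacent only to bin $t$. Its edge has weight $\frac3{16}\sum_j w_jn_{jt}$, where $n_{jt}$ counts the occurrences of $t$ in $e_j$. For $j\le m$, ball $n+j$ arrives with probability $\eta/m$ and has edges of weight $mw_j/\eta$ to the bins in $e_j$.

Given a policy, let $x_t=1$ if bin $t$ is free after the first $n$ balls, and $x_t=0$ otherwise. Then $x$ is independent of the later arrivals. Given $x$, ball $n+j$ contributes at most $w_j$ in expectation, and contributes nothing if $x$ vanishes on $e_j$. So the policy earns at most $\E[\phi(x)]\le\opt(\phi)$.

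Conversely, a policy can realize an optimal $x$ and then match every later ball that has a free neighbor. When ball $n+j$ arrives, it is the first of the last $m$ balls to arrive with probability at least $1-\eta$. Hence
\[
(1-\eta)\opt(\phi)\le\opton\le\opt(\phi).
\]
For small enough $\eta$, the theorem follows from Lemma~\ref{lem:gap} and Proposition~\ref{prop:rag}.
\end{proof}

\section{Algorithmic Results}\label{sec:algo}

In this section we prove the first part of Theorem~\ref{thm:main}.

\paragraph{\underline{Weights.}}
Let $\deg_t\in[0,1]$ be the total weight of the constraints of $\phi$ that contain $x_t$. In each round $\tau$ we compute an estimate $\hat p_t^\tau\in[0,1]$ of $p_t^\tau=\E[\deg_t\mid\F_\tau]$, for every $t$. Set $\hat p_t^{n+1}=p_t^{n+1}=\deg_t$. Let $\rho_t^\tau$ be the least power of two that is at least $\max\{\theta,\hat p_t^1,\dots,\hat p_t^\tau\}$. These weights are nondecreasing in $\tau$, and lie in the set $\calL$ of powers of two in $[\theta,1]$. Note that $|\calL|=O(\log N)$.

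The final weights are $\rho_t=\rho_t^{n+1}\ge\deg_t$, and their sum is $T=\sum_t\rho_t$. A coordinate $i=(t,a)$ inherits the weights of $t$, and $R$ denotes the $d\times d$ diagonal matrix with entries $\rho_i$.

From now on we regard the estimates $\hat p^\tau$ as part of the signal $\omega_\tau$, so that $R$ is a function of the scenario. They are computed from the past with fresh coins. Hence this changes neither $\opton$ nor the martingales $p_t^\tau$, and the enlarged game has a polynomial-time simulator.

\begin{lemma}\label{lem:weights}
For all $t,\tau\in[n]$ we have $\E[\rho_t\mid\F_\tau]=O(\log N)\cdot\rho_t^\tau$. Moreover, $\E[T]=\tO(\Wb)$.
\end{lemma}
\begin{proof}
Let $p^*=\max_{s\ge\tau}p_t^s\le1$. Then $\rho_t\le\rho_t^\tau+2(\theta+p^*)$. Doob's inequality gives $\Pr[p^*>\lambda\mid\F_\tau]\le p_t^\tau/\lambda$. Integrating, $\E[p^*\mid\F_\tau]\le\theta+p_t^\tau\ln(1/\theta)$. The first claim follows because $\theta\le\rho_t^\tau$ and $p_t^\tau\le2\rho_t^\tau$. For the second, take $\tau=1$ and use $\rho_t^1\le2(\theta+p_t^1)$ and $\sum_t\deg_t\le kW(\phi)$.
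\end{proof}

\paragraph{\underline{Forecasts.}}
For a random symmetric matrix $Z$, define its \emph{forecast} $\J Z$ by
\[
(\J Z)_{st}=\E\big[Z_{st}\mid\F_{\max(s,t)}\big].
\]
If $Z$ is produced by a randomized procedure, the expectation also averages over its coins. Conditional expectations are self-adjoint, so
\begin{equation}\label{eq:adjoint}
\E\ip{\J Z}{Z'}=\E\ip{Z}{\J Z'}.
\end{equation}
We write $\hJ Z$ for the symmetric matrix of estimates of the entries of $\J Z$. Its submatrix $(\hJ Z)_{\le\tau}$ can be computed by round $\tau$. We use the pair of dual norms
\[
\|Z\|_R=\|R^{1/2}ZR^{1/2}\|_1,\qquad \|Z\|_R^*=\|R^{-1/2}ZR^{-1/2}\|_{op}.
\]
For an SDP solution, $\sigma=R^{1/2}XR^{1/2}/T$ has trace $1$. Let $\Ent(X)=-T\tr(\sigma\log\sigma)$. This lies in $[0,T\ln d]$, and by Proposition~\ref{prop:pinsker} it is $(1/T)$-strongly concave with respect to $\|\cdot\|_R$.

\subsection{The Algorithm}

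The algorithm has two parameters: a small constant $\eta>0$, and an integer $\kappa=(\log N)^{O(1)}$ with $\kappa\le N$. Its first component is Algorithm~\ref{alg:plan}, which maps a complete scenario to an SDP solution. The estimates $\hJ X_r$ and $\hJ\Gamma_r$ are computed by running the same procedure, up to the relevant line of iteration $r$, on simulated scenarios. The function $\sign$ acts on eigenvalues.

\begin{algorithm}[H]
\caption{Planning on a scenario $\omega$}\label{alg:plan}
\begin{algorithmic}[1]
\For{$r=1,\dots,K$, where $K=\kappa^4$}
\State $(X_r,\mu_r)\gets$ an SDP solution maximizing $F_r(X,\mu):=r\,\phi(\mu)-\kappa\sum_{r'<r}\ip{G_{r'}}{X}+\kappa^3\Ent(X)$
\State $\Gamma_r\gets R^{1/2}\sign\big(R^{1/2}(X_r-\hJ X_r)R^{1/2}\big)R^{1/2}$
\State $G_r\gets\Gamma_r-\hJ\Gamma_r$
\EndFor
\State \textbf{output} $(X,\mu)=\frac1K\sum_r(X_r,\mu_r)$
\end{algorithmic}
\end{algorithm}

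By construction,
\begin{equation}\label{eq:gamma}
\|\Gamma_r\|_R^*\le1\qquad\text{and}\qquad\ip{\Gamma_r}{X_r-\hJ X_r}=\|X_r-\hJ X_r\|_R .
\end{equation}
In particular, the entries of $\Gamma_r$ lie in $[-1,1]$. Performing $r$ iterations takes $N^{O(1)}$ runs of the first $r-1$ iterations, plus polynomial work. So Algorithm~\ref{alg:plan} runs in time $N^{O(K)}$.

The second component is our main technical lemma, which we prove in Section~\ref{sec:cover}. A subscript $I$ denotes the principal submatrix on a set $I$ of coordinates.

\begin{lemma}[Online covering]\label{lem:cover}
Suppose that in each round $\tau$ we receive an $\F_\tau$-measurable symmetric matrix $H_\tau$, indexed by a fixed set $I_\tau$ of coordinates. Suppose there is a random $d\times d$ matrix $A\succeq0$, with $\tr(RA)\le2d^2$ always, such that
\[
H_\tau\preceq\E[A\mid\F_\tau]_{I_\tau}\qquad\text{for all }\tau.
\]
Then a deterministic polynomial-time algorithm, which sees only $H_\tau$ and $\rho^\tau$ in round $\tau$, outputs online $d\times d$ matrices $0\preceq M_1\preceq\dots\preceq M_n$ such that
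\[
H_\tau\preceq(M_\tau)_{I_\tau}\ \text{ for all }\tau,\qquad\text{and}\qquad\E[\tr(RM_n)]=\tO\big(\E[\tr(RA)]+\theta d\big).
\]
\end{lemma}

Let $D=\lceil\eta^{-3}\rceil$. Fix a finite $\eta$-net inside the ball of radius $2$ in $\RR^D$, and let $V$ be the set of $q$-tuples of net points. Apply Lemma~\ref{lem:round} to $V$ with parameter $10\eta$. The resulting distribution over maps $f$ is a table of constant size, which we build into Algorithm~\ref{alg:play}.

\begin{algorithm}[H]
\caption{Playing the game}\label{alg:play}
\begin{algorithmic}[1]
\State draw $f:V\to[q]$, and start $D$ independent copies of an empty vector $\zeta$
\For{rounds $\tau=1,\dots,n$}
\State observe the signal and update the weights $\rho^\tau$
\State compute the new entries of $Y_{\le\tau}$, where $Y=\hJ X$ and $X$ is the output of Algorithm~\ref{alg:plan}
\State obtain $M_\tau$ from Lemma~\ref{lem:cover} with $H_\tau=-Y_{\le\tau}$\label{line:cover}
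\For{each copy of $\zeta$}
\State if $\tau>1$, add to $\zeta$ an independent sample of $\mathcal N\big(0,(M_\tau-M_{\tau-1})_{\le\tau-1}\big)$\label{line:noise}
\State draw block $\tau$ of $\mathcal N\big(0,(Y+M_\tau)_{\le\tau}\big)$, conditioned on the earlier blocks being $\zeta$\label{line:extend}
\State record this block as $z_\tau\in\RR^q$, and append it to $\zeta$
\EndFor
\State for $a\in[q]$, let $v_{\tau,a}\in\RR^D$ list the $D$ copies of $z_{\tau,a}/\sqrt D$
\State let $c_{\tau,a}$ be the net point nearest to $v_{\tau,a}$, and \textbf{play} $x_\tau=f(c_{\tau,1},\dots,c_{\tau,q})$
\EndFor
\end{algorithmic}
\end{algorithm}

The next theorem says that on most constraints, the recorded vector $z=(z_1,\dots,z_n)$ has nearly the second moments of a good SDP solution. In its statement, $(X,\mu)$ is the output of Algorithm~\ref{alg:plan} on the true scenario, with independent coins. This run takes place only in the analysis.

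\begin{theorem}\label{thm:moments}
Algorithm~\ref{alg:play} is well defined. Moreover, there are numbers $\delta_j\ge0$, one per constraint of $\phi$ and determined by $\omega$, $X$ and $Y$, such that the following hold.
\begin{enumerate}
\item[(a)] $\E[\phi(\mu)]\ge\opton-\tO(\Wb/\kappa)$.
\item[(b)] $\E\big[\sum_jw_j\delta_j\big]=\tO(\Wb/\kappa)$.
\item[(c)] Given $\omega$, $X$, $\mu$ and $Y$, each copy of $z$ is a centered Gaussian vector. If $\delta_j\le1$, then $|\mathrm{Cov}(z_i,z_{i'})-X_{ii'}|\le5\sqrt{\delta_j}$ for all coordinates $i,i'$ of the variables in $e_j$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition on $\omega$, $X$, $\mu$ and $Y$, and consider a constraint with $\delta_j\le\eta^2$. For coordinates $i,i'$ of its variables, $\ip{v_i}{v_{i'}}$ is an average of $D$ independent terms. By (c), each term has variance $O(1)$ and mean within $5\eta$ of $X_{ii'}$. By Chebyshev's inequality, with probability $1-O(\eta)$ all these inner products are within $6\eta$ of the entries of $X$. The vectors then have norm at most $2$, and moving them to the net changes each inner product by at most $4\eta$. So the resulting tuple is $10\eta$-consistent with $\mu_j$, viewed as a distribution on $[q]^k$.

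Since $f$ is independent of everything else, Lemma~\ref{lem:round} shows that this constraint pays at least $\alpha_\Lambda\E_{\mu_j}[P_j]-O(\eta)$ in expectation. The remaining constraints have total weight at most $\eta^{-2}\sum_jw_j\delta_j$. By (a) and (b),
\[
\E[\phi(x)]\ \ge\ \alpha_\Lambda\opton-O(\eta)\Wb-\tO\big(\Wb/(\kappa\eta^2)\big).
\]
Choose $\kappa=\eta^{-3}(\log N)^{O(1)}$ so that the last term is at most $\eta\Wb$. This is possible because the factors hidden in $\tO$ do not depend on $\kappa$. As $\opton\ge c_\Lambda\Wb$, taking $\eta$ to be a small multiple of $\varepsilon$ gives the claimed ratio. The running time is $N^{O(\kappa^4)}=2^{(\log N)^{O(1)}}$.
\end{proof}

It remains to prove Lemma~\ref{lem:cover} and Theorem~\ref{thm:moments}.

\subsection{Analysis: Online Covering}\label{sec:cover}

We first compare the cost of a single update with the progress it makes.

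\begin{lemma}\label{lem:step}
Let $\theta I\preceq Q\preceq BI$ and $0\preceq A\preceq BI$. Let $u$ be a unit vector with $u^\top Au\ge u^\top Qu$. Put $\xi=Q^{1/2}u$ and $Q'=Q+\xi\xi^\top$. Then, for $L=\ln(256B^3/\theta^3)$,
\[
\tr Q'-\tr Q\le L\cdot\ip{A}{\log Q'-\log Q}.
\]
\end{lemma}
\begin{proof}
The left side is $|\xi|^2=u^\top Qu\ge\theta$. For $\lambda>0$, let $\xi_\lambda=(Q+\lambda I)^{-1}\xi$, and note that $\xi^\top\xi_\lambda\le|u|^2=1$. The integral formula for the logarithm and the Sherman--Morrison formula give
\begin{equation}\label{eq:log}
\log Q'-\log Q=\int_0^\infty\frac{\xi_\lambda\xi_\lambda^\top}{1+\xi^\top\xi_\lambda}\,d\lambda\ \succeq\ \frac12\int_0^\infty\xi_\lambda\xi_\lambda^\top\,d\lambda .
\end{equation}

Next we recover $u$ from the vectors $\xi_\lambda$. For every $\gamma>0$,
\[
\int_0^\infty\frac{\sqrt\gamma}{\gamma+\lambda}\,\frac{d\lambda}{\sqrt\lambda}=\pi .
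\]
Let $\lambda_0=\theta^2/(16B)$ and $\lambda_1=16B^2/\theta$. For $\gamma\in[\theta,B]$, the part of this integral outside $[\lambda_0,\lambda_1]$ is at most $2\sqrt{\lambda_0/\theta}+2\sqrt{B/\lambda_1}=\sqrt{\theta/B}$. Applying this to each eigenvalue of $Q$, we get
\[
\int_{\lambda_0}^{\lambda_1}\xi_\lambda\,\frac{d\lambda}{\sqrt\lambda}=\pi u-u',\qquad\text{where } |u'|\le\sqrt{\theta/B}.
\]
Now $|A^{1/2}u|\ge|\xi|$ and $|A^{1/2}u'|\le\sqrt\theta\le|\xi|$. By the triangle and Cauchy--Schwarz inequalities, and then \eqref{eq:log},
\[
(\pi-1)^2|\xi|^2\le\int_{\lambda_0}^{\lambda_1}\frac{d\lambda}{\lambda}\cdot\int_{\lambda_0}^{\lambda_1}|A^{1/2}\xi_\lambda|^2\,d\lambda\le2L\cdot\ip{A}{\log Q'-\log Q}.
\]
The lemma follows since $(\pi-1)^2>2$.
\end{proof}

If the weights were known in advance, repeating this update would suffice. To handle changing weights, we work in a space with one copy of each coordinate for each possible weight, and then map back. A \emph{dyadic interval} is a set of integers of the form $(j2^m,(j+1)2^m]$. Let $h=\lfloor\log_2n\rfloor+1$.

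\begin{proof}[Proof of Lemma~\ref{lem:cover}]
\emph{Step 1: lifting.} Let $d'=d|\calL|$, and index $\RR^{d'}$ by pairs $(i,\ell)$ with $\ell\in\calL$. Define linear maps $S_\tau:\RR^d\to\RR^{d'}$ and $U:\RR^{d'}\to\RR^d$ on basis vectors by
\[
S_\tau\mathbf e_i=(\rho_i^\tau)^{-1/2}\,\mathbf e_{(i,\rho_i^\tau)},\qquad U\mathbf e_{(i,\ell)}=\mathbf 1[\ell\le\rho_i]\cdot\sqrt\ell\;\mathbf e_i .
\]
The map $S_\tau$ is known in round $\tau$, while $U$ is used only in the analysis. We have $US_\tau=I$ for all $\tau$, and $UU^\top\preceq2R$. So the PSD matrix $A'=U^\top AU$ satisfies
\[
S_\tau^\top A'S_\tau=A\qquad\text{and}\qquad\tr A'\le2\tr(RA)\le4d^2 .
\]
Let $A'_\tau=\E[A'\mid\F_\tau]$. By hypothesis, $H_\tau\preceq(S_\tau^\top A'_\tau S_\tau)_{I_\tau}$.

\emph{Step 2: covering in the lifted space.} Start with $Q=Q_0=\theta I$. In round $\tau$, repeat the following while $H_\tau\not\preceq(S_\tau^\top QS_\tau)_{I_\tau}$. Find $v$ supported on $I_\tau$ with $v^\top H_\tau v>v^\top S_\tau^\top QS_\tau v$, scaled so that $u=S_\tau v$ is a unit vector. Create the vector $\xi=Q^{1/2}u$, and add $\xi\xi^\top$ to $Q$. Let $Q_\tau$ be the value of $Q$ at the end of the round.

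Every update has $|\xi|^2=u^\top Qu<u^\top A'_\tau u\le4d^2$, and doubles $\det Q$. After a total of $r$ updates we therefore have $2^r\theta^{d'}\le(\theta+4d^2r)^{d'}$. Since $\log_2(1+y)\le2\sqrt y$, this gives $r\le16(dd')^2/\theta$. So the procedure takes polynomial time, and $Q\preceq BI$ throughout, for some fixed $B=N^{O(1)}$ with $B\ge4d^2$.

Applying Lemma~\ref{lem:step} with the matrix $A'_\tau$ to each update of round $\tau$ gives
\[
\tr Q_\tau-\tr Q_{\tau-1}\le L\cdot\ip{A'_\tau}{\log Q_\tau-\log Q_{\tau-1}}.
\]
Both $Q_\tau$ and $Q_{\tau-1}$ are $\F_\tau$-measurable, so in expectation we may replace $A'_\tau$ by $A'$. The sum over $\tau$ then telescopes. Using $\log Q_n-\log Q_0\preceq\ln(B/\theta)I$, we obtain
\begin{equation}\label{eq:trQ}
\E[\tr Q_n]\le\theta d'+L\ln(B/\theta)\cdot\E[\tr A']=\tO\big(\theta d+\E[\tr(RA)]\big).
\end{equation}

\emph{Step 3: mapping back monotonically.} The matrices $S_\tau^\top Q_\tau S_\tau$ dominate $H_\tau$, but need not increase with $\tau$. We fix this with the dyadic decomposition of Rademacher and Menshov.

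Regard $Q_0$ as coming from $d'$ vectors $\sqrt\theta\,\mathbf e_{(i,\ell)}$ created in round $1$. For each created vector $\xi$, let $y_\xi^\tau=S_\tau^\top\xi$ if $\xi$ was created by round $\tau$, and $y_\xi^\tau=0$ otherwise. Then $S_\tau^\top Q_\tau S_\tau=\sum_\xi y_\xi^\tau(y_\xi^\tau)^\top$. Define
\[
M_\tau=h\sum_\xi\ \sum_{\text{dyadic }(a,b]\subseteq(0,\tau]}(y_\xi^b-y_\xi^a)(y_\xi^b-y_\xi^a)^\top .
\]
This matrix can be computed in round $\tau$, and it is nondecreasing in $\tau$. The interval $(0,\tau]$ is a disjoint union of at most $h$ dyadic intervals, and $y^0_\xi=0$. So Cauchy--Schwarz gives $M_\tau\succeq S_\tau^\top Q_\tau S_\tau$, and hence $H_\tau\preceq(M_\tau)_{I_\tau}$.

To bound the cost, fix a coordinate $i$ and a vector $\xi$ created in round $s$. The entry $(y_\xi^\tau)_i$ changes only in round $s$ and when $\rho_i^\tau$ increases, so at most $|\calL|$ times. Thus at most $h|\calL|$ of the dyadic differences are nonzero at $i$. Also, $(y_\xi^\tau)_i^2\le\sum_\ell\xi_{(i,\ell)}^2/\rho_i^s$ for all $\tau$. Let $Z_{i,s}$ be the sum of $\sum_\ell\xi_{(i,\ell)}^2$ over the vectors created in round $s$. Then
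\[
\tr(RM_n)\le4h^2|\calL|\sum_{i,s}\frac{\rho_i}{\rho_i^s}\,Z_{i,s}.
\]
Since $Z_{i,s}/\rho_i^s$ is $\F_s$-measurable, Lemma~\ref{lem:weights} bounds the expectation of each summand by $O(\log N)\E[Z_{i,s}]$. Finally, $\sum_{i,s}Z_{i,s}=\tr Q_n$, and \eqref{eq:trQ} completes the proof.
\end{proof}

\subsection{Analysis: Planning}

The number of iterations we need depends on the size of the matrices $G_r$. Different rows of $\J\Gamma_r$ are conditioned on different information, so Jensen's inequality does not bound its norm. We use Lemma~\ref{lem:cover} instead.

\begin{lemma}\label{lem:stein}
If $\Gamma$ is a random symmetric matrix with $\|\Gamma\|_R^*\le1$ always, then $\E\big[T\cdot(\|\J\Gamma\|_R^*)^2\big]=\tO(\Wb)$.
\end{lemma}
\begin{proof}
Write $\Gamma=\Delta+\Delta^\top$, where $\Delta$ consists of the blocks below the diagonal and half of each diagonal block. We have $\|\Delta\|_R^*\le h+1$, by the usual bound on triangular truncation \cite{KP70}. Indeed, the part below the diagonal is a sum of at most $h$ matrices, one per dyadic length. Each is a direct sum of submatrices, with rows in the right half of a dyadic interval and columns in its left half. So each has norm at most $1$.

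Let $\Delta_t$ be block row $t$ of $\Delta$, and put $C_t=\Delta_t^\top\Delta_t/\rho_t\succeq0$. Then
\begin{equation}\label{eq:sumC}
\sum_tC_t=\Delta^\top R^{-1}\Delta\preceq(h+1)^2R .
\end{equation}
We have $\J\Gamma=\bar\Delta+\bar\Delta^\top$, where $\bar\Delta$ has block rows $\bar\Delta_t=\E[\Delta_t\mid\F_t]$. The conditional Cauchy--Schwarz inequality gives $\bar\Delta_t^\top\bar\Delta_t\preceq\E[\rho_t\mid\F_t]\cdot\E[C_t\mid\F_t]$. By Lemma~\ref{lem:weights} and $\rho_t^t\le\rho_t$,
\begin{equation}\label{eq:barD}
\bar\Delta^\top R^{-1}\bar\Delta\preceq O(\log N)\sum_t\E[C_t\mid\F_t].
\end{equation}

Choose a random vector $y$ with $y^\top Ry=T$ that attains the norm of $\bar\Delta$, that is, $y^\top\bar\Delta^\top R^{-1}\bar\Delta y=T(\|\bar\Delta\|_R^*)^2$. Let $A=yy^\top$, so that $\tr(RA)=T\le n$. Apply Lemma~\ref{lem:cover} to the full matrices $H_t=\E[A\mid\F_t]$. We get a matrix $M_n$ that dominates every $H_t$ and has $\E[\tr(RM_n)]=\tO(\E[T]+\theta d)=\tO(\Wb)$. By \eqref{eq:sumC},
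\[
\sum_t\E\ip{A}{\E[C_t\mid\F_t]}=\sum_t\E\ip{H_t}{C_t}\le\E\Big\langle M_n,\sum_tC_t\Big\rangle\le(h+1)^2\,\E[\tr(RM_n)]=\tO(\Wb).
\]
Together with \eqref{eq:barD} and $\|\J\Gamma\|_R^*\le2\|\bar\Delta\|_R^*$, this proves the lemma.
\end{proof}

\begin{lemma}\label{lem:plan}
The output of Algorithm~\ref{alg:plan} satisfies
\[
\E[\phi(\mu)]\ge\opton-\tO(\Wb/\kappa)\qquad\text{and}\qquad\E\|X-\J X\|_R=\tO(\Wb/\kappa).
\]
\end{lemma}
\begin{proof}
Fix the scenario and all coins. For $r\ge1$, let $\Psi_r$ be the maximum of $F_r(X',\mu')-\kappa\ip{G_r}{X'}$ over SDP solutions $(X',\mu')$. Let $\Psi_0$ be the maximum of $\kappa^3\Ent(X')$, so that $\Psi_0\le\kappa^3T\ln d$. By strong concavity,
\[
F_r(X',\mu')\le F_r(X_r,\mu_r)-\frac{\kappa^3}{2T}\|X'-X_r\|_R^2 .
\]
The definitions also give $F_r(X_r,\mu_r)\le\phi(\mu_r)+\Psi_{r-1}$. Write $g_r=\|G_r\|_R^*$. Since $\kappa g_ry-\kappa^3y^2/(2T)\le Tg_r^2/(2\kappa)$ for every real $y$, we get
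\[
\Psi_r\le\Psi_{r-1}+\phi(\mu_r)-\kappa\ip{G_r}{X_r}+\frac{Tg_r^2}{2\kappa}.
\]
Let $(X^*,\mu^*)$ be the integral SDP solution given by the assignment that an optimal deterministic policy makes on this scenario. Then $\Psi_K\ge\sum_r\big(\phi(\mu^*)-\kappa\ip{G_r}{X^*}\big)$. Summing over $r$ and dividing by $K=\kappa^4$,
\begin{equation}\label{eq:regret}
\frac1K\sum_r\Big(\phi(\mu_r)-\kappa\ip{G_r}{X_r-X^*}\Big)\ \ge\ \phi(\mu^*)-\frac{T\ln d}{\kappa}-\frac1{2\kappa K}\sum_rTg_r^2 .
\end{equation}

Now take expectations. A policy does not see the future, so $\J X^*=X^*$. By \eqref{eq:adjoint}, $\E\ip{\Gamma_r-\J\Gamma_r}{X^*}=0$. The estimates have error at most $\theta^2$ per entry, so $|\E\ip{G_r}{X^*}|\le d^2\theta^2$. In the same way, \eqref{eq:adjoint} and \eqref{eq:gamma} give
\[
\E\ip{G_r}{X_r}\ \ge\ \E\ip{\Gamma_r}{X_r-\J X_r}-d^2\theta^2\ \ge\ \E\|X_r-\J X_r\|_R-3d^2\theta^2 .
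\]
Finally, $g_r\le1+\|\J\Gamma_r\|_R^*+d\theta$, so $\E[Tg_r^2]=\tO(\Wb)$ by Lemmas~\ref{lem:weights} and~\ref{lem:stein}. We substitute these bounds in \eqref{eq:regret}, and use convexity of the norm and $\kappa d^2\theta^2=O(\Wb/\kappa)$. This gives
\[
\E[\phi(\mu)]-\kappa\,\E\|X-\J X\|_R\ \ge\ \opton-\tO(\Wb/\kappa).
\]
The first claim is immediate. The second follows because $\E[\phi(\mu)]\le\Wb$ and $\opton\ge0$.
\end{proof}

\subsection{Putting the Pieces Together}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Part (a) is in Lemma~\ref{lem:plan}. Define $A\succeq0$ by letting $R^{1/2}AR^{1/2}$ be the matrix absolute value of $R^{1/2}(X-Y)R^{1/2}$. Then
\[
-A\preceq X-Y\preceq A\qquad\text{and}\qquad\tr(RA)=\|X-Y\|_R\le2d^2 .
\]
Since $X\succeq0$, we have $-Y\preceq A$. Fix the coins used to compute $Y$, which are independent of the scenario. Then $Y_{\le\tau}$ is $\F_\tau$-measurable, and so $-Y_{\le\tau}\preceq\E[A\mid\F_\tau]_{\le\tau}$. Hence Lemma~\ref{lem:cover} applies in Line~\ref{line:cover} of Algorithm~\ref{alg:play}. The covariance matrices in Lines~\ref{line:noise} and~\ref{line:extend} are therefore PSD, and the algorithm is well defined. Averaging over the fixed coins and using Lemma~\ref{lem:plan},
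\begin{equation}\label{eq:total}
\E\big[\tr(R(A+M_n))\big]=\tO(\Wb/\kappa).
\end{equation}

Let $\delta_j$ be the sum of $(A+M_n)_{ii}$ over the coordinates $i$ of the distinct variables in $e_j$. Since $\deg_t\le\rho_t$, we have $\sum_jw_j\delta_j\le\tr(R(A+M_n))$. So \eqref{eq:total} gives (b).

For (c), condition on $\omega$, $X$, $\mu$ and $Y$, and consider one copy. All its variables are linear functions of independent centered Gaussians. We claim that $\zeta$ has covariance $(Y+M_\tau)_{\le\tau}$ after round $\tau$. Indeed, by induction Line~\ref{line:noise} raises its covariance to $(Y+M_\tau)_{\le\tau-1}$, and Line~\ref{line:extend} extends it correctly.

Let $\zeta$ now denote the final vector, and let $i,i'$ be coordinates of variables in $e_j$. The matrix $Y+M_n-X$ lies between $-(A+M_n)$ and $A+M_n$. It is thus a difference of two PSD matrices whose sum is $A+M_n$, and so
\[
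\big|\E[\zeta_i\zeta_{i'}]-X_{ii'}\big|\le\tfrac12\big((A+M_n)_{ii}+(A+M_n)_{i'i'}\big)\le\delta_j .
\]
If $i$ lies in block $t$, then $\zeta_i-z_i$ is the sum of the noise added after round $t$. Its variance is $(M_n-M_t)_{ii}\le\delta_j$. When $\delta_j\le1$ we also have $\E[\zeta_i^2]\le2$. By Cauchy--Schwarz,
\[
\big|\E[z_iz_{i'}]-X_{ii'}\big|\le\delta_j+2\sqrt{2\delta_j}+\delta_j\le5\sqrt{\delta_j}.\qedhere
\]
\end{proof}

\section{Applying and Generalizing the Algorithm}

\paragraph{Stochastic Satisfiability.}
In MAX-SSAT, some of the variables belong to nature. We fold them into the instance.

\begin{proof}[Proof of Corollary~\ref{cor:ssat}]
Let $\Lambda$ consist of the eight disjunctions of three literals. Since variables may repeat, this includes shorter clauses and tautologies. Give each of the $m$ clauses weight $1/m$, and let the signals be nature's bits. Let $\phi$ be the formula obtained by substituting these bits, writing satisfied clauses as tautologies and dropping falsified ones. This is a $\Lambda$-game of polynomial size, with $\Wb\ge1/2$.

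The algorithm of Karloff and Zwick \cite{KZ97}, whose analysis was completed in \cite{Zwi02}, earns $7/8$ of the value of a relaxation that is no stronger than the basic SDP. So $\alpha_\Lambda\ge7/8$, and Theorem~\ref{thm:main} gives the algorithm. The hardness is H\aa stad's theorem for MAX-3SAT \cite{Has01}, which is the case where nature's variables appear in no clause.
\end{proof}

\paragraph{Nearly Satisfiable Games.}
We used $\alpha_\Lambda$ only through the inequality $\opt\ge\alpha_\Lambda\sdp$ in Lemma~\ref{lem:round}. Suppose instead that $\opt(\phi)\ge a\cdot\sdp(\phi)-b\cdot W(\phi)$ for all $\Lambda$-instances, with constants $a,b\ge0$. The same proof then gives an online algorithm earning at least $a\cdot\opton-(b+\varepsilon)\Wb$. So every affine guarantee of the offline SDP carries over, including those tailored to nearly satisfiable instances.

\section{Conclusions and Open Questions}

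Alternating with nature can make a CSP PSPACE-hard to approximate closely. We showed that, under UGC, it does not move the ratio achievable in quasi-polynomial time.

The first open question is whether polynomial time suffices. Our exponent comes from the number of planning iterations, so a positive answer seems to need either constantly many iterations or a way to share simulations among them. A second question concerns ratios just above $\alpha_\Lambda$. They are NP-hard under UGC; for which $\Lambda$ are they PSPACE-hard?

Finally, the threshold for \ride{} remains open. The proof of Theorem~\ref{thm:hard} makes no use of adaptivity. It would be interesting to know whether the hardest matching instances, like the hardest games, are offline problems in disguise.

\appendix
\section{Omitted Proof of Section~\ref{sec:prelims}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
We may assume that $\eta$ is small. Call a pair $(P,e)\in\Lambda\times V^k$ a \emph{test} if $e$ is $\eta$-consistent with some distribution. Attach to each test a consistent distribution that maximizes the expectation of $P$. There are finitely many tests and finitely many maps $f$.

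A probability distribution $(w_j)$ over tests is a $\Lambda$-instance $\psi$ on the variable set $V$, with attached distributions $\mu_j$. By the minimax theorem, it suffices to show that $\opt(\psi)\ge\alpha_\Lambda\sum_jw_j\E_{\mu_j}[P_j]-O(\eta)$ for each such $\psi$. Since $\opt(\psi)\ge\alpha_\Lambda\sdp(\psi)$, it is enough to prove
\begin{equation}\label{eq:robust}
\sdp(\psi)\ge\sum_jw_j\E_{\mu_j}[P_j]-O(\eta).
\end{equation}
We ignore variables that appear in no test.

Suppose two positions $r,r'$ of a test hold the same variable. Consistency gives $\Pr[y_r=a,\ y_{r'}=b]\le2\eta$ for $a\ne b$. So we may keep one position per distinct variable, and view $\mu_j$ as a distribution over assignments to the variables of $e_j$. This changes its payoff by $O(\eta)$.

For each variable $c$, let $p_c$ be its marginal under one of the $\mu_j$ that contain it. Its marginal under any other is within $2\eta$ in each entry. Define the centered vectors $\bar c_a=c_a-p_{c,a}\sum_bc_b$, which satisfy $\sum_a\bar c_a=0$. For variables $c,c'$ of $e_j$, possibly equal, expanding the inner product gives
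\[
p_{c,a}\,p_{c',b}+\ip{\bar c_a}{\bar c'_b}=\Pr_{\mu_j}[x_c=a,\ x_{c'}=b]\pm O(\eta).
\]
The left side, taken over all pairs of variables, defines a PSD matrix. Its $(c,c')$ block has row sums $p_c$ and column sums $p_{c'}$. Let $X^\circ$ be this matrix with each diagonal block replaced by $\diag(p_c)$. Each replacement adds a symmetric block that has entries $O(\eta)$ and annihilates the all-ones vector $\mathbf 1$.

The moment matrix $X^u$ of a uniformly random assignment is the sum of a constant PSD matrix and the block-diagonal matrix with blocks $\frac1q(I-\mathbf 1\mathbf 1^\top/q)$. Hence $X=(1-\beta)X^\circ+\beta X^u$ is PSD when $\beta$ is a large enough multiple of $\eta$.

On the variables of $e_j$, the blocks of $X^\circ$ form a consistent family of signed one- and two-variable marginals, within $O(\eta)$ of those of $\mu_j$. Identify $[q]$ with $\mathbb Z_q$. Prescribing such a family is the same as prescribing the Fourier coefficients supported on at most two variables. Changing these coefficients of $\mu_j$ gives a signed measure $\mu_j^\circ$ of total mass $1$ that has exactly these marginals and is pointwise within $O(\eta)$ of $\mu_j$.

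If $\beta$ is a large enough multiple of $\eta$, then $(1-\beta)\mu_j^\circ$ plus $\beta$ times the uniform distribution is nonnegative. It is therefore a distribution, it agrees with $X$, and its payoff is within $O(\eta)$ of that of $\mu_j$. This proves \eqref{eq:robust}.
\end{proof}

\end{document}
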